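\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Quasiconformal reflections and balls in the $3$-sphere]{Bing meets Ahlfors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $2$-sphere in $\bS^3$ is the fixed point set of a quasiconformal reflection if and only if both of its complementary domains are homotopically uniform. We also show that a domain bounded by a quasisymmetric $2$-sphere is a quasisymmetric ball if and only if it is homotopically uniform. Quasiconformal and bilipschitz Schoenflies theorems in dimension three follow.
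\end{abstract}

\maketitle

\section{Introduction}

By a theorem of P.A.~Smith \cite{Smith}, an orientation-reversing involution of $\bS^3$ fixes either two points or a topological $2$-sphere. In the latter case it interchanges the two complementary domains of the sphere, and we call it a \emph{reflection}. In this article we determine which $2$-spheres are fixed by quasiconformal reflections.

In the plane the answer is due to Ahlfors \cite{Ahlfors}. A Jordan curve admits a quasiconformal reflection if and only if it admits a bilipschitz one, if and only if it satisfies the three point condition. These curves are exactly the images of a circle under quasiconformal maps of $\bS^2$.

Two new phenomena appear in dimension three. The first is topological. A $2$-sphere in $\bS^3$ is \emph{tame} if a homeomorphism of $\bS^3$ takes it to the equator, and Bing \cite{Bing52} found a reflection whose fixed point set is not tame. Onninen and Pankka \cite{OP} constructed such wild reflections in $W^{1,p}$ for each $p<2$, motivated by the question of Heinonen and Semmes \cite[Question 26]{HS} whether a wild reflection can be quasiconformal. Freedman and Starbird \cite{FS} proved that Bing's example has no quasiconformal, or even H\"older continuous, conjugate. Grillet \cite{Grillet} proved that $(1+\frac1{4000})$-bilipschitz reflections are tame.

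The second phenomenon is metric. The product of a snowflake curve and a line admits a bilipschitz reflection, but it is not a quasisymmetric image of a plane; see Tukia \cite{Tukia}. Thus the reflection problem and the parametrization problem have different answers in space.

A necessary condition was found by Heinonen and Yang \cite{HY}: the complementary domains of the fixed point set are uniform in a homological sense. Hamilton \cite{Hamilton} announced in 2005 that quasiconformal reflections are tame, and that their fixed point sets are characterized by a uniformity condition on rescalings. He has also announced a mapping theorem for domains in $\R^3$. To our knowledge the proofs have not been published, and even tameness is treated as open in \cite{Grillet} and in the recent survey \cite{DPT}.

Our characterization uses a variant of the homotopical uniformity of V\"ais\"al\"a \cite{V88}. Identify $\bS^3$ with $\R^3\cup\{\infty\}$. A \emph{Jordan domain} is a component of the complement of a topological $2$-sphere. A \emph{normalized copy} of a Jordan domain $\Omega$ is an image $U$ of $\Omega$ under a M\"obius transformation for which $0,\infty\in\partial U$. For such $U$ we denote
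\[
U(R,\eps)=\{y\in U \colon |y|<R,\ \dist(y,\partial U)>\eps\},
\]
where distances are Euclidean.

\begin{definition}\label{def:uniform}
A Jordan domain $\Omega$ is \emph{homotopically uniform} if there is $c\ge1$ with the following property. For each $\eps>0$ there is $\delta>0$ such that, for every normalized copy $U$ of $\Omega$ and $k\in\{0,1\}$, every map $\bS^k\to U(1,\eps)$ is null-homotopic in $U(c,\delta)$.
\end{definition}

In other words, at all locations and scales, points can be joined and loops can be contracted without travelling far and without coming close to the boundary. The last requirement makes the condition stable under limits. For instance, in the finite stages of Alexander's horned sphere small loops bound small disks, but these disks pass through narrower and narrower gaps.

\begin{theorem}\label{thm:main}
For a topological $2$-sphere $\Sigma\subset\bS^3$ the following are equivalent:
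\begin{enumerate}
\item $\Sigma$ is the fixed point set of a quasiconformal reflection;
\item $\Sigma$ is the fixed point set of a bilipschitz reflection;
\item both components of $\bS^3\setminus\Sigma$ are homotopically uniform.
\end{enumerate}
\end{theorem}

Condition (3) implies that $\Sigma$ is tame, so there are no wild quasiconformal reflections.

The proof has two halves. For the necessity of (3), we fold many parallel spheres into one side of $\Sigma$ and make them disjoint by cut and paste. A count of intersection points shows that the innermost sphere can be cleared off $\Sigma$. The cut and paste is classical; compare the exchange arguments of Meeks and Yau \cite{MY}. The count is in the spirit of the obstructions of Freedman and Skora \cite{FSk} and Semmes \cite{Semmes}. For the sufficiency, we show that all normalized copies are parametrized by a compact family of embeddings of the ball. We then run Connelly's proof \cite{Connelly} of the collaring theorem at all scales. The resulting homeomorphism is regularized by a theorem of Tukia and V\"ais\"al\"a \cite{TV}.

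\subsection{Connection to the mapping problem in space}

The second half of the proof concerns one complementary domain at a time. It gives the following substitute for the Riemann mapping theorem.

\begin{theorem}\label{thm:ball}
The closure of a Jordan domain $\Omega\subset\bS^3$ is quasisymmetrically equivalent to the closed $3$-ball if and only if $\Omega$ is homotopically uniform and $\partial\Omega$ is quasisymmetrically equivalent to $\bS^2$.
\end{theorem}

Here $\partial\Omega$ may be wild from the other side. Since quasiconformal maps between uniform domains are quasim\"obius \cite{V85}, the theorem also tells which uniform Jordan domains are quasiconformally equivalent to the ball. The two-sided version is a Schoenflies theorem.

\begin{theorem}\label{thm:schoenflies}
Let $\Sigma$ and $\Sigma'$ be $2$-spheres in $\bS^3$ all of whose complementary domains are homotopically uniform. Then each quasisymmetric (resp.\ bilipschitz) homeomorphism $\Sigma\to\Sigma'$ extends to a quasiconformal (resp.\ bilipschitz) homeomorphism of $\bS^3$.

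A quasisymmetric (resp.\ bilipschitz) embedding $\bS^2\to\bS^3$ has such an extension if and only if both complementary domains of its image are homotopically uniform.
\end{theorem}

\begin{corollary}\label{cor:conjugacy}
Two quasiconformal reflections of $\bS^3$ are quasiconformally conjugate if and only if their fixed point sets are quasisymmetrically equivalent. If the fixed point set of a quasiconformal reflection is Ahlfors $2$-regular, then the reflection is quasiconformally conjugate to a linear one.
\end{corollary}

These results reduce the recognition of quasispheres to the intrinsic uniformization problem for metric $2$-spheres, to which we add nothing. The proofs use compactness and give no explicit constants. Orientation-preserving involutions are not considered.

\section{Topological and metric preliminaries}

We denote by $q$ the chordal metric of $\bS^3$ and by $B_q(x,r)$ its balls. Metric notions on $\bS^3$ refer to $q$. We write $B(R)=\{y\in\R^3\colon |y|<R\}$ and $\bar B^3=\bar B(1)$. We fix a PL structure on $\bS^3$ which is standard on $\R^3$.

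\subsection{Spheres in the $3$-sphere}

An open set is \emph{$1$-ULC} if, for each $\eps>0$, there is $\delta>0$ such that each loop in it of diameter less than $\delta$ is null-homotopic in a subset of diameter less than $\eps$.

\begin{theorem}[Bing \cite{Bing57,Bing61}; see also \cite{BC}]\label{thm:bing}
Let $\Sigma\subset\bS^3$ be a $2$-sphere.
\begin{enumerate}
\item There are embeddings $\Sigma\to\bS^3$ with polyhedral image arbitrarily close to the inclusion.
\item If a complementary domain of $\Sigma$ is $1$-ULC, then its closure is a $3$-cell. If both are, then $\Sigma$ is tame.
\end{enumerate}
\end{theorem}

\begin{theorem}[Craggs \cite{Craggs}]\label{thm:craggs}
Let $\Sigma\subset\bS^3$ be a $2$-sphere, tame or not, and $\eps>0$. There is $\delta>0$ with the following property. If $e_0,e_1\colon\Sigma\to\bS^3$ are embeddings with tame images which move points less than $\delta$, then $e_1=H\circ e_0$ for a homeomorphism $H$ of $\bS^3$ which moves points less than $\eps$.
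\end{theorem}

The tame case of this theorem follows from the PL case. Indeed, by Moise's approximation theorem \cite{Moise}, an embedding with tame image becomes PL after composition with a homeomorphism arbitrarily close to the identity.

A family of $2$-spheres in $\bS^3$ is \emph{equi-locally connected} if, for each $\eps>0$, there is $\delta>0$ such that each map of $\bS^0$ or $\bS^1$ into a member of the family, with image of diameter less than $\delta$, is null-homotopic in a subset of that member of diameter less than $\eps$.

\begin{theorem}[Whyburn \cite{Whyburn}, Hamstrom and Dyer \cite{HD}]\label{thm:whyburn}
Suppose that an equi-locally connected sequence of $2$-spheres $\Sigma_j$ converges in the Hausdorff metric to a set $\Sigma$ with more than one point. Then $\Sigma$ is a $2$-sphere, and there are homeomorphisms $\Sigma\to\Sigma_j$ converging uniformly to the inclusion.
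\end{theorem}

We use the following observation without further mention. Let $N$ be a neighborhood of a $2$-sphere $\Sigma$. An embedding $e$ close enough to the inclusion is homotopic to it in $N$. Hence $e(\Sigma)$ separates two points outside $N$ if and only if $\Sigma$ does.

\subsection{Quasisymmetric and solid maps}

An embedding $\phi$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $q(\phi x,\phi y)\le\eta(t)\,q(\phi x,\phi z)$ whenever $q(x,y)\le t\,q(x,z)$. A homeomorphism of $\bS^3$ is quasiconformal, that is, its linear dilatation is uniformly bounded, if and only if it is quasisymmetric \cite{Heinonen}.

\begin{lemma}\label{lem:glue}
A homeomorphism $F$ of $\bS^3$ which is quasisymmetric (resp.\ bilipschitz) on the closure of each complementary domain of a $2$-sphere $\Sigma$ is quasiconformal (resp.\ bilipschitz).
\end{lemma}

\begin{proof}
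Let $x\in\Sigma$. For small $r$ there is $y\in\Sigma$ with $q(x,y)=r$. Then $q(Fz,Fx)\approx q(Fy,Fx)$ whenever $q(z,x)=r$. Thus the linear dilatation is bounded on $\Sigma$, as it is off $\Sigma$. For the bilipschitz case, split a geodesic at a point where it crosses the sphere.
\end{proof}

We pass from a small ball to a normalized copy as follows. Given a $2$-sphere $\Sigma$ and $x\in\Sigma$, rotate a point of $\Sigma$ at distance at least $\frac12\diam\Sigma$ from $x$ to $\infty$, and then translate the image of $x$ to $0$. The resulting M\"obius transformation $\gamma_x$ satisfies
\begin{equation}\label{eq:zoom}
|\gamma_xy-\gamma_xy'|\approx q(y,y')\qquad\text{for } y,y'\in B_q(x,\tfrac14\diam\Sigma),
\end{equation}
with constants depending only on $\diam\Sigma$. We call the maps $r^{-1}\gamma_x$, $r>0$, \emph{zooms}. They take the complementary domains of $\Sigma$ to normalized copies.

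A \emph{height} on a metric space is a positive function $h$. On a Jordan domain the height is always the chordal distance to the boundary. A homeomorphism $F$ between spaces with heights is \emph{solid} if, for each $\eps>0$, there is $\delta>0$ such that
\[
d(p,p')\le\delta\,h(p)\quad\text{implies}\quad d(Fp,Fp')\le\eps\,h(Fp),
\]
and the same holds for $F^{-1}$. Compositions of solid maps are solid. For domains, solidity means that $F$ and $F^{-1}$ are uniformly continuous in the quasihyperbolic metrics.

\begin{theorem}[Tukia and V\"ais\"al\"a {\cite[Section 7]{TV}}]\label{thm:TV}
Let $F_0\colon\Omega\to\Omega'$ be a solid homeomorphism of Jordan domains. Then there is a homeomorphism $F\colon\Omega\to\Omega'$ which is bilipschitz in the quasihyperbolic metrics and satisfies $q(Fz,F_0z)\le\frac12h(F_0z)$ for all $z\in\Omega$.
\end{theorem}

In \cite{TV} the domains are Euclidean. This makes no difference, since stereographic projection from an exterior point is bilipschitz on a Jordan domain. The bilipschitz property gives $\eps_0>0$ such that
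\begin{equation}\label{eq:local}
\frac{q(Fz,Fz')}{h(Fz)}\approx\frac{q(z,z')}{h(z)}\qquad\text{whenever either ratio is at most }\eps_0 .
\end{equation}

Let now $\phi\colon\partial\Omega\to\partial\Omega'$ be a quasisymmetric homeomorphism, and put
\[
D(x,s)=\diam\phi\big(\partial\Omega\cap\bar B_q(x,s)\big).
\]
Clearly $D(x,s)\le D(y,s+q(x,y))$. Since $\partial\Omega$ is connected, quasisymmetry gives
\begin{equation}\label{eq:D}
\begin{gathered}
D(x,2s)\lesssim D(x,s),\qquad D(x,q(x,y))\approx q(\phi x,\phi y),\\
D(x,ts)\le\eta_1(t)D(x,s)\quad\text{for } t\le1,\ s\le4,
\end{gathered}
\end{equation}
where $\eta_1(t)\to0$ as $t\to0$. A homeomorphism $F\colon\Omega\to\Omega'$ \emph{follows} $\phi$ if
\begin{equation}\label{eq:follow}
q(Fz,\phi x)\approx h(Fz)\approx D(x,h(z))
\end{equation}
whenever $z\in\Omega$ and $x$ is a boundary point nearest to $z$.

\begin{lemma}\label{lem:regularize}
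If some solid homeomorphism $\Omega\to\Omega'$ follows $\phi$, then $\phi$ extends to a quasisymmetric homeomorphism $\bar\Omega\to\bar\Omega'$. If $\phi$ is bilipschitz, so is the extension.
\end{lemma}

\begin{proof}
The map $F$ given by Theorem \ref{thm:TV} also follows $\phi$. Extend it by $\phi$; then \eqref{eq:follow} holds on $\bar\Omega$. Let $z,z'\in\bar\Omega$ be distinct, with nearest boundary points $x,x'$, and put $r=q(z,z')$, $h=h(z)$, $h'=h(z')$ and $\varrho=q(Fz,Fz')$. We claim that
\begin{equation}\label{eq:formula}
\varrho\approx\Delta(r):=\frac{r}{r+h}\,D(x,r+h).
\end{equation}
For $r\le\eps_0h$ this follows from \eqref{eq:local} and \eqref{eq:follow}.

Let $r>\eps_0h$. Then $h$, $h'$ and $q(x,x')$ are $\lesssim r$, and $\Delta(r)\approx D(x,r)$. The triangle inequality through $\phi x$ and $\phi x'$ gives $\varrho\lesssim D(x,r)$. Conversely, \eqref{eq:local} gives $h(Fz)\lesssim\varrho$, and hence $h(Fz')\lesssim\varrho$. By \eqref{eq:follow} and \eqref{eq:D}, the numbers $D(x,h)$, $D(x',h')$ and $D(x,q(x,x'))$ are all $\lesssim\varrho$. One of $h$, $h'$ and $q(x,x')$ is at least $r/3$, so $D(x,r)\lesssim\varrho$. This proves \eqref{eq:formula}.

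The function $\Delta$ is increasing and doubling. Let $t\le\frac14$. If $h\ge\sqrt t\,r$, then $\Delta(tr)\le(t+\sqrt t)\Delta(r)$. If $h<\sqrt t\,r$, then $\Delta(tr)\le\eta_1(2\sqrt t)\Delta(r)$. Thus $F$ is quasisymmetric. If $\phi$ is bilipschitz, then $\Delta(r)\approx r$.
\end{proof}

\section{Folding and uncrossing spheres}

Fix two points $a,b\in\bS^3$. A map of a $2$-sphere into $\bS^3\setminus\{a,b\}$ is \emph{odd} if it represents the nonzero element of $H_2(\bS^3\setminus\{a,b\};\Z/2)$. An embedded sphere is odd if and only if it separates $a$ from $b$.

A PL immersion of a closed surface is \emph{simple} if its singular set consists of finitely many disjoint simple closed curves, along each of which two sheets cross transversally, and the preimage of each such double curve consists of two circles.

\begin{lemma}\label{lem:uncross}
Let $A$ be a disjoint union of $m$ two-spheres, and let $\rho\colon A\to\bS^3\setminus\{a,b\}$ be a simple immersion which is odd on each component. Let $N$ be a neighborhood of the double curves. Then there are $m$ pairwise disjoint embedded odd PL spheres whose union agrees with $\rho(A)$ outside $N$.
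\end{lemma}

\begin{proof}
We remove the double curves one at a time. Near a double curve the image is the product of the curve and a cross. There are two ways to cut along the curve and reconnect the four half-sheets in adjacent pairs. Both take place in $N$ and leave the other double curves unchanged. It suffices to show that one of them again gives $m$ odd spheres.

Suppose that the two preimage circles lie on different spheres, and divide these into disks $D_1,D_1'$ and $D_2,D_2'$. The two reconnections give the pairs of spheres
\[
\{D_1\cup D_2,\ D_1'\cup D_2'\}\qquad\text{and}\qquad\{D_1\cup D_2',\ D_1'\cup D_2\}.
\]
The classes of $D_1\cup D_2$ and $D_1\cup D_2'$ add up to the odd class of $D_2\cup D_2'$. Hence one of the pairs contains an odd sphere. The two classes in a pair add up to $1+1=0$, so the other sphere of that pair is also odd.

Suppose next that the circles lie on the same sphere, and divide it into two disks and an annulus. One reconnection attaches each disk to the opposite end of the annulus. This gives a sphere with the same class modulo $2$.
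\end{proof}

The main step of this section is the following engulfing statement.

\begin{proposition}\label{prop:engulf}
Let $f$ be a reflection which fixes $0$ and $\infty$ and is $L$-bilipschitz on $\R^3$. Let $\Omega$ be a complementary domain of its fixed point set $\Sigma$. Then each continuum $K\subset\Omega\cap\bar B(1)$ lies in the interior of a PL $3$-cell contained in $\Omega\cap B(3L^2)$.
\end{proposition}

\begin{proof}
Let $\Omega^*=f(\Omega)$. Let $\Pi\colon\bS^3\to\bar\Omega$ be the folding map, equal to the identity on $\bar\Omega$ and to $f$ on $\Omega^*$. Fix $a\in K$ and put $b=f(a)$.

\smallskip
\emph{Step 1: Parallel spheres.}
We have $K\cup f(K)\subset\bar B(L)$. Choose a point $p\notin\Sigma\cup\bar B(3L/2)$. The set $\bS^3\setminus(B(3L/2)\cup\{p\})$ deformation retracts to $\partial B(3L/2)$. This deforms the odd sphere $\Sigma$ to an odd singular sphere in
\[
M=B(2L)\setminus(K\cup f(K)).
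\]
In the component of $M$ containing it, the classes which are not odd form a proper $\pi_1$-invariant subgroup of $\pi_2$. By the sphere theorem \cite[Chapter 4]{Hempel}, $M$ contains an embedded odd PL sphere. A PL bicollar of this sphere gives a Lipschitz function $u\colon\R^3\to[0,1]$ whose level sets $S_t=u^{-1}(t)$, $0<t<1$, are odd PL spheres in $M$.

The map $\Pi|S_t$ misses $K$, and it is odd. Indeed, let $Q$ be the $3$-cell bounded by $S_t$ which contains $a$. Since $b\notin Q$, the map $\Pi|Q$ has degree $1$ at $a$ and degree $0$ at $b$, modulo $2$.

\smallskip
\emph{Step 2: Tethers.}
Take a cubical grid of mesh $\delta$ in $\R^3$, and let $X$ be the union of the closed cubes contained in $\Omega$. We take $\delta$ so small that $K$ lies in the interior of $X$ and
\[
6\delta(1+L)\Lip(u)<1 .
\]
The boundary of $X$ is a union of squares of the grid. Let $\cP$ be the finite set of those which meet $\bar B(3L^2)$.

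Each $P\in\cP$ is a face of a cube which meets $\Sigma$. In this cube, draw a segment from a vertex of $P$ towards a point of $\Sigma$, and stop at the first point $z_P$ of $\Sigma$. The interior of the segment lies in the relative interior of a cell of the grid which contains $z_P$. Hence the segment meets $X$ only at its initial vertex.

The \emph{tether} $T_P$ is the union of this segment and the four edges of $P$. It is a connected graph in $\Omega\cup\{z_P\}$ of length at most $6\delta$. Let $T$ be the union of the tethers, regarded as a finite graph with the points $z_P$ among its vertices.

\smallskip
\emph{Step 3: Choice of levels.}
Put $n_P(t)=\#\big(S_t\cap(T_P\cup f(T_P))\big)$. The integral of the multiplicity of a Lipschitz function on an arc is its total variation. Thus
\[
\int_0^1n_P(t)\,dt\le6\delta(1+L)\Lip(u)<1 .
\]
By the law of large numbers there are $m$ and distinct levels $t_1,\dots,t_m$ such that $\sum_in_P(t_i)<m$ for all $P\in\cP$, and such that $A=\bigcup_iS_{t_i}$ contains no vertex of $T$.

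We move $A$ by a small PL isotopy which is supported in $\Omega$ and slides the finitely many points of $A\cap T$ along $T$. In this way we arrange that $A\cap f(A)\cap T=\varnothing$, without changing the intersection numbers. Then the sets
\[
Z_P=A\cap\Pi^{-1}(T_P)=A\cap(T_P\cup f(T_P))
\]
satisfy $\#Z_P<m$, and $f(y)\notin A$ for $y\in Z_P$. For each such $y$, choose a closed disk neighborhood $E_y$ of $y$ in $A\setminus\Sigma$ with $f(E_y)\cap A=\varnothing$. For each $P$, choose also an open ball $V_P$ around $z_P$ whose closure misses $\Pi(A)$ and $X$.

\smallskip
\emph{Step 4: Approximating the fold.}
By Theorem \ref{thm:bing}, there is an embedding $e\colon\Sigma\to\bS^3$, arbitrarily close to the inclusion, whose image $\Sigma'$ is polyhedral and transverse to $A$. The embedding $f\circ e$ also has tame image and is close to the inclusion. Theorem \ref{thm:craggs} gives a homeomorphism $H$ close to the identity with $H\circ f\circ e=e$. Then $g=H\circ f$ is close to $f$, fixes $\Sigma'$ pointwise, and interchanges its two sides. By the relative form of Moise's approximation theorem, we may take $g$ to be PL.

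Let $C$ be the $3$-cell bounded by $\Sigma'$ which contains $a$, and $C^*$ the other one. The surfaces
\[
A_+=A\cap C\qquad\text{and}\qquad A_-=g(A\cap C^*)
\]
are properly embedded in $C$ and have the same boundary. By a small isotopy of $C$, move $A_-$ so that it is transverse to $A_+$ and its boundary curves become disjoint parallel copies of those of $A_+$. Join corresponding boundary curves by thin annuli in $\Sigma'$. The result is the image of a simple immersion $\rho\colon A\to C$. Its double curves are the components of $A_+\cap A_-$, and they lie in the interior of $C$.

As the approximations improve, $\rho$ converges uniformly to $\Pi|A$. Also, each compact subset of $\Omega$ eventually lies in the interior of $C$, and each compact subset of $\Omega^*$ eventually lies outside $C$. We may therefore fix $\rho$ and $C$ with the following properties:
\begin{enumerate}
\item $\rho$ is odd on each component, and $\rho(A)\subset B(3L^2)\setminus K$;
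\item $\rho(A)\cap T_P\subset\bigcup_{y\in Z_P}\rho(E_y)$ for each $P\in\cP$;
\item the disks $\rho(E_y)$ contain no double points;
\item $b\notin C$, and the squares in $\cP$ lie in the interior of $C$;
\item each $V_P$ misses $\rho(A)$ and is not contained in $C$.
\end{enumerate}
For (3), note that a double point has one preimage on each side of $\Sigma'$, whereas $f(E_y)$ has positive distance from $A$.

By (4) and (5), the set $V_P\cup(\bS^3\setminus C)$ is connected and contains $b$. Hence
\begin{equation}\label{eq:side}
\text{a sphere in $C\setminus V_P$ does not separate $z_P$ from $b$.}
\end{equation}

\smallskip
\emph{Step 5: A sphere missing the tethers.}
Apply Lemma \ref{lem:uncross} with $N\subset C\cap B(3L^2)$ so small that it misses $K$, the tethers, the disks $\rho(E_y)$, and the points $z_P$ together with the balls $V_P$, slightly shrunk if necessary. We obtain $m$ disjoint odd spheres in $C\cap B(3L^2)$. Each disk $\rho(E_y)$ lies in one of them. By (2), each tether $T_P$ therefore meets at most $\#Z_P<m$ of the spheres.

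The $3$-cells which contain $a$ and are bounded by these spheres are nested. By \eqref{eq:side}, the point $z_P$ lies outside all of them. If $T_P$ met the innermost sphere $S$, then by connectedness it would meet all $m$ spheres. Thus $S$ misses every tether.

\smallskip
\emph{Step 6: Conclusion.}
The sphere $S$ misses the edges of the squares in $\cP$. In general position it meets $\partial X$ in circles contained in the interiors of these squares. Take a circle which is innermost in its square, and surger $S$ along the disk it bounds. One of the two resulting spheres is odd. Repeating this, we obtain an odd PL sphere
\[
S'\subset C\cap B(3L^2)
\]
which misses $\partial X$, $K$, the tethers and the balls $V_P$.

We claim that $S'\subset X$. Otherwise $S'\cap X=\varnothing$. The segment from $a$ to $0\in\Sigma$ first meets $\partial X$ in some $P\in\cP$. The initial part of this segment, the square $P$ and the tether $T_P$ then join $a$ to $z_P$ in the complement of $S'$. Since $S'$ is odd, this contradicts \eqref{eq:side}.

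Thus $S'\subset\Omega$. The connected set $\bS^3\setminus\Omega$ contains $b$ and $\infty$. Hence the $3$-cell bounded by $S'$ which contains $a$ lies in $\Omega\cap B(3L^2)$, and it has $K$ in its interior.
\end{proof}

\begin{proposition}\label{prop:necessity}
The complementary domains of the fixed point set of a bilipschitz reflection of $\bS^3$ are homotopically uniform.
\end{proposition}

\begin{proof}
Let $\cR$ be the class of reflections which change cross-ratios at most by a factor $\Lambda$. The given reflection belongs to $\cR$ for some $\Lambda$, and $\cR$ is invariant under M\"obius conjugation. Suppose that $f\in\cR$ fixes $0$ and $\infty$. Cross-ratios involving $\infty$, and a third fixed point, give
\[
\frac{|fx-fy|}{|x-y|}\le\Lambda\frac{|fx|}{|x|}\le\Lambda^2 .
\]
So $f$ is $L$-bilipschitz on $\R^3$ with $L=\Lambda^2$. Applying Proposition \ref{prop:engulf} to conjugates by zooms, we see that the complementary domains of each member of $\cR$ are $1$-ULC. By Theorem \ref{thm:bing}, their closures are $3$-cells.

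Put $c=3L^2$, and suppose that Definition \ref{def:uniform} fails for this $c$ and some $\eps>0$. Then there are $k\in\{0,1\}$, reflections $f_j\in\cR$ whose fixed point sets $\Sigma_j$ contain $0$ and $\infty$, complementary domains $U_j$, and maps $\sigma_j\colon\bS^k\to U_j(1,\eps)$ which are not null-homotopic in $U_j(c,1/j)$.

After passing to a subsequence, $f_j$ converges to an orientation-reversing involution $f$. We may also assume that the sets $\Sigma_j$ and the images of $\sigma_j$ converge in the Hausdorff metric. The limit of $\Sigma_j$ is a continuum joining $0$ to $\infty$, and $f$ fixes it. By Smith's theorem $f$ is a reflection, and $f\in\cR$. Let $\Sigma$ be its fixed point set. A compact set in $\R^3\setminus\Sigma$ stays at a definite distance from $\Sigma_j$ for large $j$.

Since $\Sigma_j$ separates $y$ from $f_j(y)$, we have $|f_j(y)-y|\ge\eps$ on the image of $\sigma_j$. Hence the limit $K$ of these images misses $\Sigma$.

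Let $k=1$. Then $K$ is a continuum, and by Proposition \ref{prop:engulf} it lies in the interior of a $3$-cell in $B(c)\setminus\Sigma$. For large $j$ this cell contains the image of $\sigma_j$ and lies in $U_j(c,1/j)$. This is a contradiction.

Let $k=0$, and let the two points $a_j,b_j$ of $\sigma_j$ converge to $a,b$. If $a$ and $f(b)$ were on the same side of $\Sigma$, then $a_j$ and $f_j(b_j)$ would be on the same side of $\Sigma_j$ for large $j$, which is false. So $a$ and $b$ lie in the same complementary domain $U$ of $\Sigma$. Folding the segment $[a,b]$ gives a path in $\bar U\cap\bar B(L)$. Since $\bar U$ is a $3$-cell, we may push this path into $U\cap B(c)$. For large $j$ we obtain a path from $a_j$ to $b_j$ in $U_j(c,1/j)$, again a contradiction.
\end{proof}

\section{Uniformly tame domains}

\begin{definition}
A Jordan domain is \emph{uniformly tame} if there is a compact set $\cE$ of embeddings $\bar B^3\to\bS^3$, in the uniform topology, such that the closure of each normalized copy is $E(\bar B^3)$ for some $E\in\cE$.
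\end{definition}

By compactness, the embeddings in $\cE$ and their inverses have a common modulus of continuity.

\begin{lemma}\label{lem:easy}
A Jordan domain whose closure is quasisymmetrically equivalent to $\bar B^3$ is uniformly tame. A uniformly tame domain is homotopically uniform.
\end{lemma}

\begin{proof}
A quasisymmetric map is quasim\"obius, and composition with M\"obius transformations preserves its distortion function. Each normalized copy has a boundary point of norm one. After precomposition with a M\"obius self-map of the ball, the closure of each copy is thus parametrized by a map which takes three prescribed points of $\bS^2$ to $0$, $\infty$ and a unit vector. Uniformly quasim\"obius embeddings normalized in this way have compact closure in the space of embeddings \cite{V85}. This proves the first claim.

For the second claim, the common modulus of continuity gives $c$ such that each $E\in\cE$ with $0\in E(\bS^2)$ maps the convex hull of $E^{-1}(B(1/c))$ into $B(1)$. Let $U$ be a normalized copy. Then so is $c^{-1}U$; let $E\in\cE$ parametrize its closure. The set $E^{-1}(c^{-1}U(1,\eps))$ lies in a ball $\bar B(1-\delta_1)$, where $\delta_1>0$ does not depend on $U$. So does its convex hull. The image of this hull under $cE$ is a contractible set which contains $U(1,\eps)$ and lies in $U(c,\delta)$, with $\delta$ independent of $U$.
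\end{proof}

\begin{lemma}\label{lem:duality}
Suppose that both complementary domains of a $2$-sphere are homotopically uniform with constant $c$. Let $\Sigma$ be a M\"obius image of this sphere through $0$ and $\infty$. Then, for $k=0,1$, each map $\bS^k\to\Sigma\cap B(1)$ is null-homotopic in $\Sigma\cap B(c)$.
\end{lemma}

\begin{proof}
We use coefficients in $\Z/2$. For an open ball $B$, Alexander and Poincar\'e duality give isomorphisms
\[
\tilde H_k(B\setminus\Sigma)\cong H_{k+1}(B,B\setminus\Sigma)\cong H^{2-k}_c(B\cap\Sigma)\cong H_k(B\cap\Sigma),
\]
natural with respect to inclusions of balls. The inclusion of $B(1)\setminus\Sigma$ into $B(c)\setminus\Sigma$ induces zero on $H_1$ and a map of rank at most one on $\tilde H_0$. Hence $\Sigma\cap B(1)$ lies in one component of $\Sigma\cap B(c)$. Moreover, each simple closed curve in $\Sigma\cap B(1)$ is null-homologous in $\Sigma\cap B(c)$, and therefore bounds a disk there. Such curves normally generate the fundamental group of each component of $\Sigma\cap B(1)$.
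\end{proof}

\begin{proposition}\label{prop:tame}
Let $\Omega$ be a homotopically uniform Jordan domain. Suppose that either $\bS^3\setminus\bar\Omega$ is homotopically uniform or $\partial\Omega$ is quasisymmetrically equivalent to $\bS^2$. Then $\Omega$ is uniformly tame.
\end{proposition}

\begin{proof}
The boundaries of the normalized copies have diameter $2$, and they are equi-locally connected. In the first case this follows from Lemma \ref{lem:duality} and \eqref{eq:zoom}. In the second case they are parametrized by a compact set of embeddings of $\bS^2$, as in the proof of Lemma \ref{lem:easy}.

By \eqref{eq:zoom}, there are also $c_1,r_1>0$ and a positive function $\delta_1$ with the following property.
\begin{itemize}
\item[$(*)$] Let $U$ be a normalized copy, $x\in\partial U$ and $r\le r_1$. A loop in $U\cap B_q(x,r)$ at distance at least $\eps r$ from $\partial U$ is null-homotopic in $U\cap B_q(x,c_1r)$ at distance at least $\delta_1(\eps)r$ from $\partial U$.
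\end{itemize}
In particular, each normalized copy is $1$-ULC, and its closure is a $3$-cell.

\smallskip
\emph{Step 1: Limits of normalized copies.}
Let $U_j$ be a sequence of normalized copies. After passing to a subsequence, Theorem \ref{thm:whyburn} shows that $\partial U_j$ converges to a $2$-sphere $\Sigma$, and gives homeomorphisms $e_j\colon\Sigma\to\partial U_j$ converging to the inclusion. After passing to a further subsequence, one complementary domain $U$ of $\Sigma$ has the property that its compact subsets eventually lie in $U_j$, while compact subsets of $\bS^3\setminus\bar U$ eventually miss $\bar U_j$. Thus $\bar U_j\to\bar U$.

The domain $U$ is $1$-ULC. Indeed, a small loop in $U$ near $\Sigma$ lies in $U_j$ for large $j$, at a distance from $\partial U_j$ bounded below independently of $j$. By $(*)$ it bounds a small singular disk whose distance from $\partial U_j$ is bounded below independently of $j$. For large $j$ this disk misses $\Sigma$. By Theorem \ref{thm:bing}, $\bar U$ is a $3$-cell.

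We claim that there are homeomorphisms $\bar U\to\bar U_j$ converging to the inclusion. Radial shrinking in the $3$-cells gives embeddings $p\colon\bar U\to U$ and $p_j\colon\bar U_j\to U_j$ as close to the identity as we wish. The spheres $p(\Sigma)$ and $p_j(\partial U_j)$ are bicollared, hence tame by the generalized Schoenflies theorem. For large $j$, Theorem \ref{thm:craggs} gives a homeomorphism $H$ of $\bS^3$ close to the identity with
\[
H\circ p|\Sigma=p_j\circ e_j .
\]
A fixed small ball with closure in $U$ lies in both $p(\bar U)$ and $p_j(\bar U_j)$, and $H$ keeps its center inside it. Hence $H$ maps $p(\bar U)$ onto $p_j(\bar U_j)$. The map $p_j^{-1}\circ H\circ p$ is the required homeomorphism.

\smallskip
\emph{Step 2: A compact family.}
Let $\cF$ be the closure, in the Hausdorff metric, of the set of closures of normalized copies. It is compact, and by Step 1 its members are $3$-cells. If $Q_j\to Q$ in $\cF$, then there are homeomorphisms $Q\to Q_j$ converging to the inclusion. For closures of normalized copies this follows by applying Step 1 to subsequences. In general, first replace $Q_j$ by such a closure which is homeomorphic to it by a map moving points less than $1/j$.

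Let $\cG$ be the space of embeddings $\bar B^3\to\bS^3$ with image in $\cF$. It is a $G_\delta$-subset of $C(\bar B^3,\bS^3)$, so we may fix a complete metric inducing its topology. The map $\pi\colon\cG\to\cF$, $E\mapsto E(\bar B^3)$, is continuous and surjective. By the previous paragraph it is open.

The rest is a standard lifting argument. By openness and compactness, we may choose inductively finite sets $\cE_n\subset\cG$ such that the $\pi$-images of the open $2^{-n}$-balls centered in $\cE_n$ cover $\cF$, and $\cE_{n+1}$ lies in the union of these balls. The closure $\cE$ of $\bigcup_n\cE_n$ is totally bounded, hence compact. Each fiber of $\pi$ is closed and has distance zero from $\cE$. Thus $\pi(\cE)=\cF$.
\end{proof}

\section{Solid collars}

Let $\Omega$ be a uniformly tame domain and $\Sigma=\partial\Omega$. We attach an external collar to $\bar\Omega$ by setting
\[
\hat\Omega=(\bar\Omega\times\{0\})\cup(\Sigma\times[0,\infty)),\qquad d((y,s),(y',s'))=q(y,y')+|s-s'| .
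\]
We identify $\bar\Omega$ with $\bar\Omega\times\{0\}$. The plan is to push the external collar into $\Omega$, one scale at a time.

\subsection{One scale}

\begin{lemma}\label{lem:push}
There are $r_0\in(0,1)$, $C\ge1$ and, for $0<r\le r_0$, homeomorphisms $G_r$ of $\hat\Omega$ with the following properties:
\begin{enumerate}
\item $G_r(y,s)=(y,s-r)$ for $s\ge r$;
\item $G_r(z)=z$ for $z\in\Omega$ with $h(z)\ge2r$;
\item $d(G_rp,p)\le Cr$ for all $p\in\hat\Omega$;
\item for each $\eps>0$ there is $\delta>0$, independent of $r$, such that $d(p,p')\le\delta r$ implies $d(G_r^{\pm1}p,G_r^{\pm1}p')\le\eps r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r_0=\frac1{100}\diam\Sigma$. All constants below are independent of $r$. Let $\{x_i\}$ be a maximal $r$-separated subset of $\Sigma$. Let $\{\beta_i\}$ be a partition of unity on $\Sigma$ by $C/r$-Lipschitz functions, with $\beta_i$ supported in $B_q(x_i,2r)$.

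Fix $i$, and let $\gamma=r^{-1}\gamma_{x_i}$ be the zoom at $x_i$. By \eqref{eq:zoom},
\begin{equation}\label{eq:scale}
q(\gamma y,\gamma y')\approx q(y,y')/r\qquad\text{for } y,y'\in B_q(x_i,10r).
\end{equation}
Choose $E\in\cE$ with image $\gamma(\bar\Omega)$, and define a homeomorphism $J\colon\R^3\to\hat\Omega$ by
\[
J(w)=\begin{cases}\gamma^{-1}E(w),&|w|\le1,\\ \big(\gamma^{-1}E(w/|w|),\,r(|w|-1)\big),&|w|\ge1.\end{cases}
\]
By \eqref{eq:scale} and the equicontinuity of $\cE$, there is a uniform $\theta\in(0,1)$ such that $J([1-\theta,1]\xi)\subset B_q(J\xi,r)$ whenever $\xi\in\bS^2$ and $J\xi\in B_q(x_i,2r)$.

Let $R$ be the following homeomorphism of $\R^3$. On the ray through $\xi\in\bS^2$, put $\beta=\beta_i(J\xi)$. Then $R$ fixes the points of norm at most $1-\theta$, maps the interval of norms $[1-\theta,1+\beta]$ affinely onto $[1-\theta,1]$, and decreases larger norms by $\beta$. Set $P_i=J\circ R\circ J^{-1}$.

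The map $P_i$ is supported over $B_q(x_i,3r)$. It satisfies (2) and (3), and
\begin{equation}\label{eq:translate}
P_i(y,s)=(y,s-r\beta_i(y))\qquad\text{for } y\in\Sigma,\ s\ge r\beta_i(y).
\end{equation}
It also satisfies (4). For $s\ge2r$ this follows from \eqref{eq:translate}. On the part of $\hat\Omega$ over $B_q(x_i,10r)$ where $s\le4r$, the maps $J^{\pm1}$ have a uniform modulus of continuity with respect to $d/r$, by \eqref{eq:scale}. The functions $\xi\mapsto\beta_i(J\xi)$ have a uniform modulus of continuity for the same reason. Hence so do the maps $R^{\pm1}$ on bounded sets, and (4) follows.

Divide the points $x_i$ into a bounded number of $10r$-separated classes. Within a class, the supports of the maps $P_i$ are at distance at least $4r$ from each other. So their product satisfies (2)--(4) with uniform constants. Let $G_r$ be the composition of these products. It satisfies (2)--(4), and (1) follows from \eqref{eq:translate} and $\sum_i\beta_i=1$.
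\end{proof}

By (1), $G_r$ maps $\bar\Omega\cup(\Sigma\times[0,r])$ onto $\bar\Omega$, and $\Sigma\times\{r\}$ onto $\Sigma$. The set $\Sigma\times\{r\}$ has distance $r$ from $\bar\Omega$. By (4), there is therefore $\lambda\in(0,\frac12]$, independent of $r$, for which
\begin{equation}\label{eq:depth}
h(G_rz)\ge2\lambda r\qquad\text{for all } z\in\bar\Omega .
\end{equation}

\subsection{All scales}

Put $r_j=\lambda^jr_0$, $G_j=G_{r_j}$ and $s_j=r_1+\dots+r_j$, with $s_0=0$. Let $s_\infty=\lim s_j$ and
\[
W=\bar\Omega\cup(\Sigma\times[0,s_\infty)).
\]
We give $W$ the metric $d$ and the height $h(y,s)=s_\infty-s$. It is the union of the layers $L_0=\bar\Omega$ and $L_j=\Sigma\times[s_{j-1},s_j]$, $j\ge1$. On $L_j$ the height is comparable to $r_j$.

\begin{proposition}\label{prop:collar}
There is a solid homeomorphism $\Phi\colon W\to\Omega$ such that $h(\Phi p)\approx h(p)$ for all $p\in W$, and $q(\Phi p,y)\lesssim h(p)$ for $p=(y,s)\in\Sigma\times[0,s_\infty)$.
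\end{proposition}

\begin{proof}
The homeomorphism $\Phi_j=G_j\circ\dots\circ G_1$ maps $L_0\cup\dots\cup L_j$ onto $\bar\Omega$. By \eqref{eq:depth}, the set $G_{j+1}(\bar\Omega)$ has distance at least $2r_{j+2}$ from $\Sigma$. So it is fixed pointwise by all $G_l$ with $l\ge j+2$. We may thus define an injective continuous map $\Phi\colon W\to\Omega$ by
\[
\Phi=\Phi_{j+1}\quad\text{on } L_0\cup\dots\cup L_j .
\]
It is surjective. Indeed, given $z\in\Omega$, choose $j$ with $h(z)\ge2r_{j+1}$. Then $z=\Phi_j(p)$ for some $p\in L_0\cup\dots\cup L_j$, and $\Phi(p)=G_{j+1}(z)=z$.

For $1\le i\le j$, property (1) gives
\begin{equation}\label{eq:layers}
\Phi(y,s)=G_{j+1}\circ\dots\circ G_i\,(y,s-s_{i-1})\qquad\text{on } L_i\cup\dots\cup L_j .
\end{equation}
Taking $i=j$, we find for $p=(y,s)\in L_j$ that
\[
2r_{j+2}\le h(\Phi p)\le q(\Phi p,y)\lesssim r_j .
\]
On $L_0$ both heights are comparable to $1$. This proves the stated estimates.

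Suppose finally that $d(p,p')\le\frac12h(p)$ or that $q(\Phi p,\Phi p')\le\frac12h(\Phi p)$. In either case $h(p)\approx h(p')$, so the indices of the layers containing $p$ and $p'$ differ by a bounded amount. By \eqref{eq:layers}, or by the definition of $\Phi$ if one of the layers is $L_0$, the map $\Phi$ is given on these layers by an isometry followed by a bounded number of maps $G_l$ with $r_l\approx h(p)$. Lemma \ref{lem:push}(4) now shows that $\Phi$ is a solid homeomorphism.
\end{proof}

\subsection{Extension of boundary maps}

\begin{theorem}\label{thm:extension}
Let $\Omega$ and $\Omega'$ be uniformly tame domains. Then each quasisymmetric (resp.\ bilipschitz) homeomorphism $\phi\colon\partial\Omega\to\partial\Omega'$ extends to a quasisymmetric (resp.\ bilipschitz) homeomorphism $\bar\Omega\to\bar\Omega'$.
\end{theorem}

\begin{proof}
Let $\Phi\colon W\to\Omega$ and $\Phi'\colon W'\to\Omega'$ be given by Proposition \ref{prop:collar}. On the external collars we now use the height $t$ as the second coordinate. Thus $t\in(0,s_\infty]$ on $W$ and $t\in(0,s'_\infty]$ on $W'$. Define
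\[
\tau_0(y,t)=\frac1t\int_0^tD(y,s)\,ds,\qquad\tau(y,t)=s'_\infty\,\frac{\tau_0(y,t)}{\tau_0(y,s_\infty)} .
\]
By \eqref{eq:D} we have $D\lesssim\tau_0\le(1-\kappa)D$ for some $\kappa>0$. Since $t\,\partial_t\tau_0=D-\tau_0$ for almost every $t$, the function $\log\tau_0(y,\cdot)$ is increasing and uniformly bilipschitz as a function of $\log t$. If $\ell=q(y,y')\le t$, then
\[
\tau_0(y',t)\le\frac1t\int_0^tD(y,s+\ell)\,ds\le\tau_0(y,t)+\frac\ell t\,D(y,2t).
\]
The normalizing factor in $\tau$ is comparable to $1$. Hence $\tau\approx D$, the function $\log\tau$ is uniformly bilipschitz in $\log t$, and
\begin{equation}\label{eq:tau}
|\log\tau(y,t)-\log\tau(y',t)|\lesssim q(y,y')/t\qquad\text{for } q(y,y')\le t .
\end{equation}

Define a homeomorphism $\Psi\colon W\to W'$ by $\Psi(y,t)=(\phi y,\tau(y,t))$ on the external collar. On the $3$-cell $\bar\Omega$, let $\Psi$ be any homeomorphism onto $\bar\Omega'$ extending $\phi$.

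We check that $\Psi$ is solid. By compactness it suffices to consider points of the external collar. Write $\tau=\tau(y,t)$ and $\tau'=\tau(y',t')$. If $q(y,y')+|t-t'|\le\delta t$, then $q(\phi y,\phi y')\lesssim\eta_1(\delta)\tau$ and $|\tau-\tau'|\lesssim\delta\tau$. Conversely, suppose that $q(\phi y,\phi y')+|\tau-\tau'|\le\delta\tau$. Then
\[
D(y,q(y,y'))\lesssim\delta D(y,t).
\]
Since $D$ is doubling, $q(y,y')/t$ is small when $\delta$ is small. By \eqref{eq:tau}, the ratio $\tau(y',t')/\tau(y',t)$ is then close to $1$, and hence so is $t'/t$.

Thus $F_0=\Phi'\circ\Psi\circ\Phi^{-1}$ is a solid homeomorphism $\Omega\to\Omega'$. We show that it follows $\phi$. Let $z=\Phi(y,t)$, and let $x\in\partial\Omega$ be nearest to $z$. Then $q(x,y)\lesssim t\approx h(z)$, so
\[
D(x,h(z))\approx D(y,t)\approx h(F_0z)\le q(F_0z,\phi x)\le q(F_0z,\phi y)+q(\phi y,\phi x)\lesssim D(y,t).
\]
On the compact set $\Phi(\bar\Omega)$ all quantities in \eqref{eq:follow} are comparable to $1$. Lemma \ref{lem:regularize} completes the proof.
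\end{proof}

\section{Proof of Theorem \ref{thm:main} and its companions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega$ and $\Omega^*$ be the complementary domains of $\Sigma$. Note first that a bilipschitz homeomorphism $F\colon\bar\Omega\to\bar\Omega^*$ fixing $\Sigma$ pointwise defines a reflection, equal to $F$ on $\bar\Omega$ and to $F^{-1}$ on $\bar\Omega^*$. By Lemma \ref{lem:glue} this reflection is bilipschitz.

Suppose that (1) holds, and let $f$ be the reflection. Given $x\in\Sigma$ and $z\in\bS^3$, there is $y\in\Sigma$ with $q(x,y)\approx q(x,z)$. Since $f$ is quasisymmetric and fixes $x$ and $y$, we have $q(fz,x)\approx q(z,x)$. Hence $h(fz)\approx h(z)$, and $f|\Omega$ follows the identity of $\Sigma$. If $q(z,z')\le\delta h(z)$, then quasisymmetry gives $q(fz,fz')\lesssim\eta(\delta)h(fz)$. The same holds on $\Omega^*$, so $f|\Omega$ is solid. Lemma \ref{lem:regularize} now gives a map $F$ as above, and (2) follows. Clearly (2) implies (1).

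By Proposition \ref{prop:necessity}, (2) implies (3). If (3) holds, then $\Omega$ and $\Omega^*$ are uniformly tame by Proposition \ref{prop:tame}. Theorem \ref{thm:extension}, applied to the identity of $\Sigma$, gives a map $F$ as above. Thus (3) implies (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
The necessity follows from Lemma \ref{lem:easy}. Conversely, $\Omega$ is uniformly tame by Proposition \ref{prop:tame}, and a round ball is uniformly tame by Lemma \ref{lem:easy}. By Theorem \ref{thm:extension}, each quasisymmetric parametrization of $\partial\Omega$ extends to the closed ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schoenflies}]
All four complementary domains are uniformly tame by Proposition \ref{prop:tame}. Pair the two sides of $\Sigma$ with the two sides of $\Sigma'$, extend the given map to each side by Theorem \ref{thm:extension}, and apply Lemma \ref{lem:glue}. This proves the first statement.

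By Lemma \ref{lem:easy}, the two sides of a round sphere are homotopically uniform, and so are their images under a quasiconformal homeomorphism of $\bS^3$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conjugacy}]
A quasiconformal conjugacy restricts to a quasisymmetric homeomorphism between the fixed point sets. Conversely, let $f$ and $f'$ be quasiconformal reflections, and $\phi$ a quasisymmetric homeomorphism between their fixed point sets. Choose complementary domains $\Omega$ and $\Omega'$. By Theorems \ref{thm:main} and \ref{thm:schoenflies}, $\phi$ extends to a quasisymmetric homeomorphism $F\colon\bar\Omega\to\bar\Omega'$. Put $F=f'\circ F\circ f$ on $f(\bar\Omega)$. The resulting homeomorphism of $\bS^3$ conjugates $f$ to $f'$, and it is quasiconformal by Lemma \ref{lem:glue}.

Finally, let $\Sigma$ be the fixed point set of a quasiconformal reflection. A proper open subset of a $2$-sphere has the homotopy type of a graph. So Theorem \ref{thm:main}, Lemma \ref{lem:duality} and \eqref{eq:zoom} show that $\Sigma$ is linearly locally contractible. By the theorem of Bonk and Kleiner \cite{BK}, an Ahlfors $2$-regular and linearly locally contractible metric $2$-sphere is quasisymmetrically equivalent to $\bS^2$. The second claim thus follows from the first.
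\end{proof}

\end{document}
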